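\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\step}[1]{\xrightarrow{#1}}

\title{Regularity of Deterministic Pushdown Automata\\
in Randomized Quasi-Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The regularity problem asks whether a given deterministic pushdown automaton
can be replaced by a finite automaton. Stearns proved it decidable in 1967, and
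Valiant gave a doubly exponential algorithm in 1975. The only known lower bound
is $\mathsf{P}$-hardness, and narrowing this gap has been an open problem since.
We show that regularity can be decided in randomized time $n^{O(\log n)}$ with
one-sided error. In particular, the problem is not $\mathsf{NP}$-hard unless
$\mathsf{NP}$ has randomized quasi-polynomial algorithms. The algorithm uses
polynomially many pumpable stack words to build a succinct weighted automaton,
which satisfies the equations of the pushdown automaton exactly when the language
is regular. It checks these equations on random matrices of quasi-polynomial
dimension.
\end{abstract}

\section{Introduction}

A pushdown automaton may use its stack without needing it. Consider one that
reads words $a^icb^jd$, pushing a symbol for each $a$ and popping one for each
$b$. If it rejects when it runs out of symbols, then it checks that $j\le i$, and
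its language is not regular. If it carries on regardless, then it accepts
$a^*cb^*d$, although its stack is still unbounded. The \emph{regularity problem}
is to tell such cases apart: given a deterministic pushdown automaton (DPDA),
decide whether its language is regular. In other words, it asks whether a
recursive program over finite data can be implemented in constant memory.

For nondeterministic pushdown automata the problem is undecidable. For DPDA,
Stearns~\cite{Stearns} proved decidability by showing that the smallest
equivalent deterministic finite automaton, if there is one, has at most triply
exponential size. Valiant~\cite{Valiant} lowered this size bound, and the running
time, to doubly exponential. By an example of Meyer and Fischer~\cite{MF}, no
further exponential can be removed from the size bound. Shankar and
Adiga~\cite{SA} later gave a different regularity test. Jan\v{c}ar~\cite{Jancar}
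extended decidability to finiteness of pushdown systems up to bisimilarity, and
G\"oller and Parys~\cite{GP20,GP23} extended Valiant's time bound to that
setting. For DPDA regularity itself, the best published bounds are still
$\mathsf{P}$-hardness and doubly exponential time. This gap is pointed out in
\cite{GP20,BG}.

Efficient algorithms are known in special cases. Regularity is
$\mathsf{NL}$-complete for deterministic real-time one-counter
automata~\cite{BGJ}, and is in $\mathsf{P}$ for deterministic visibly pushdown
automata~\cite{LS}. Recognizability of binary deterministic rational relations is
another special case, and it is also in $\mathsf{P}$~\cite{BG}.

\paragraph*{Contributions}
We give a quasi-polynomial algorithm for arbitrary DPDA, with $\eps$-transitions
allowed.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that decides in time $n^{O(\log n)}$ whether a
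DPDA of size $n$ accepts a regular language. It is always correct if the language
is regular, and it is correct with probability at least $1/2$ otherwise.
\end{theorem}

Hence the problem is hard for none of $\mathsf{NP}$, $\mathsf{coNP}$ and
$\mathsf{PSPACE}$, unless $\mathsf{NP}\subseteq\mathsf{BPTIME}(n^{O(\log n)})$. We
do not determine whether it is in $\mathsf{P}$. The theorem also covers a case of
the equivalence problem.

\begin{corollary}\label{cor:equiv}
Equivalence of two DPDA, at least one of which accepts a regular language, can be
decided in randomized time $n^{O(\log n)}$.
\end{corollary}

An algorithm this fast cannot construct the equivalent finite automaton. We look
instead for short pumpable patterns that witness infinitely many residuals, a
strategy used for recognizability of relations by Barcel\'o et al.~\cite{BHLLN}
and by Bergstr\"a{\ss}er and Ganardi~\cite{BG}. Suppose that a stack word $\alpha$
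can be pushed repeatedly, and then popped repeatedly from a state $q$ while input
is read. If the language is regular, the configuration $q\beta$ reached below the
copies of $\alpha$ must be equivalent to $q\alpha^j\beta$ for arbitrarily large
$j$. Comparisons of this kind underlie \cite{Stearns,Valiant,Jancar,GP20}. They
leave two obstacles: there are too many of them, and each is an instance of DPDA
equivalence.

Section~\ref{sec:fold} removes the first obstacle. We show that polynomially many
short words $\alpha$ suffice, provided that they are chosen to minimize the set of
states left after popping $\alpha$ without reading input. From them we build a
succinct weighted automaton of singly exponential size, which is correct if and
only if the language is regular.

For the second obstacle we substitute random matrices for the input letters, as
Bogdanov and Wee~\cite{BW} do for noncommutative circuits and
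Worrell~\cite{Worrell} does for multitape automata. Their matrices have dimension
linear in the degree, and those of Arvind et al.~\cite{AJMR} have dimension
logarithmic in the number of monomials. Both quantities can be exponential here.
In Section~\ref{sec:matrices} we prove that dimension $(\log R)^{O(\log\log R)}$
suffices for weighted automata with $R$ states in characteristic two.
Section~\ref{sec:decide} combines the two parts, and Section~\ref{sec:conc}
discusses what remains open.

\section{Preliminaries}

Logarithms are to base two, and $\F$ is the algebraic closure of $\F_2$. A
\emph{series} over a finite alphabet $\Sigma$ is a function $S\colon\Sigma^*\to\F$,
viewed as a formal sum of words. It is \emph{proper} if $S(\eps)=0$. We identify a
language with its characteristic series. We write $S\equiv_k S'$ if $S$ and $S'$
agree on all words of length less than $k$. This relation is preserved by sums,
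by products, and by substituting proper series for letters.

The \emph{left quotient} $u^{-1}S$ maps $v$ to $S(uv)$. For a letter $a$,
\begin{equation}\label{eq:leibniz}
a^{-1}(SS')=(a^{-1}S)S'+S(\eps)\,a^{-1}S'.
\end{equation}
A vector space of series is \emph{stable} if it is closed under left quotients.
The \emph{rank} of $S$ is the rank of its Hankel matrix $(S(uv))_{u,v}$, which is
the least dimension of a stable space containing $S$. A nonzero series of rank at
most $R$ is nonzero on some word of length less than $R$. A language of finite
rank is regular, because a matrix of finite rank over $\F_2$ has finitely many
distinct rows.

A \emph{weighted automaton} with $s$ states consists of a row vector $\lambda$,
matrices $\mu(a)\in\F_2^{s\times s}$, and a column vector $\nu$. It recognizes the
series $\lambda(I-\sum_a\mu(a)a)^{-1}\nu$. Given automata for the entries of some
matrices of series, one obtains in polynomial time automata for the entries of
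their sum and product, and of the star $H^*=\sum_iH^i$ of a matrix with proper
entries. See \cite{BR} for background.

\begin{definition}
A \emph{cascade} is a list of series $S_1,\dots,S_m$ over $\Sigma$, presented as
follows. For each $i$ we are given a weighted automaton that recognizes a proper
series over $\Sigma\cup\{y_1,\dots,y_{i-1}\}$, and $S_i$ results from substituting
$S_j$ for each $y_j$. The \emph{size} of the cascade is the total size of these
automata.
\end{definition}

A DPDA has states $Q$, stack alphabet $\Gamma$, and configurations $q\beta$ with
$q\in Q$ and $\beta\in\Gamma^*$. The top of the stack is on the left. A
\emph{head} is a configuration $h=pZ$ with $Z\in\Gamma$. We write $c\step{w}c'$
for a computation that reads $w$, and $c\to^*c'$ if there is one for some $w$. The
relation $h\to^*q$ between heads and states is computable in polynomial time.

\begin{definition}
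A DPDA is \emph{normal} if every head $h$ is of one of two kinds. A \emph{silent}
head has exactly one rule, of the form $h\step{\eps}q$. A \emph{reading} head has
no $\eps$-rule and, for each $a\in\Sigma$, at most one rule, of the form
$h\step{a}qYY'$ with $Y,Y'\in\Gamma$. We put
$L(c)=\{w\mid c\step{w}q\text{ for some }q\in Q\}$. The automaton accepts
$L(h_0)$, where $h_0$ is its initial head.
\end{definition}

A configuration $c$ is \emph{reachable} if $h_0\to^*c$. A head $h$ \emph{occurs}
if some $h\beta$ is reachable. By determinism, $c\step{w}c'$ implies
$L(c')=w^{-1}L(c)$. So if $L(h_0)$ is regular, then the reachable configurations
have only finitely many distinct languages.

Normal forms of this kind are standard. We include the construction for
completeness.

\begin{lemma}\label{lem:normal}
From a DPDA accepting $L$ by final states one can compute in polynomial time a
normal DPDA accepting $L\$$, where $\$$ is a new letter.
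\end{lemma}
\begin{proof}
Put a new symbol without rules at the bottom of the stack, and split the rules so
that each writes at most two symbols. Add to the state a flag recording whether a
final state has been visited since the last input letter. The maximal
$\eps$-computation from a head $h$ either (a) empties the stack, or (b) stops in a
configuration $h'\gamma$ where $h'$ has no $\eps$-rule, or (c) is infinite.

The heads of type (a), with their resulting states, are found by saturation. From
any other head, follow the successive heads that are never popped. After
$h\step{\eps}qY$ the next one is $qY$. After $h\step{\eps}qYY'$ it is $rY'$ if $qY$
has type (a) with result $r$, and it is $qY$ otherwise. This sequence stops or
repeats within as many steps as there are heads. So we can compute the type of
$h$, the configuration $h'\gamma$ in case (b), and whether the flag is ever set.

Now replace the rules of $h$. In case (a), use the corresponding silent pop. In
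case (b), use $h\step{a}q\gamma'\gamma$ for each rule $h'\step{a}q\gamma'$. In case
(c), use no rule. In cases (b) and (c), if the flag is ever set, add a rule that
reads $\$$ and enters a new state, which silently pops every symbol.

Finally, take as new stack symbols all $\langle\sigma\rangle$, where $\sigma$ is a
possibly empty suffix of the initial stack or of a word written by a rule. If
$p\sigma\step{\eps}q$, use the rule $p\langle\sigma\rangle\step{\eps}q$. Otherwise
$p\sigma\step{\eps}h\sigma'$ for a reading head $h$, and each rule
$h\step{a}q\gamma$ yields
$p\langle\sigma\rangle\step{a}q\langle\gamma\rangle\langle\sigma'\rangle$.
\end{proof}

\section{Testing series of large rank on small matrices}\label{sec:matrices}

This section contains the algebraic part of the proof. For $R\ge4$ put
\[
d(R)=2^{(\kappa+1)(2\kappa+1)},\qquad\text{where }\kappa=\lceil\log\log R\rceil .
\]

\begin{lemma}\label{lem:dimension}
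Let $S$ be a nonzero series of rank at most $R$. Then some homogeneous component
of $S$ is nonzero at some tuple of $d(R)\times d(R)$ matrices over $\F$.
\end{lemma}

A function $T\colon I_1\times\dots\times I_m\to\F$ has, for each $0\le i\le m$, a
\emph{cut matrix}, with rows indexed by the first $i$ coordinates and columns by
the others. The \emph{width} of $T$ is the largest rank of a cut matrix. It does
not grow if we fix a coordinate, merge adjacent coordinates, or apply a linear map
to one coordinate. The width of a homogeneous noncommutative polynomial of degree
$D$ is that of its coefficient function on $\Sigma^D$; these are the ranks studied
by Nisan~\cite{Nisan}.

We say that $d$ \emph{detects} $(\ell,w)$ if every nonzero homogeneous polynomial
of degree at most $\ell$ and width at most $w$, over any finite alphabet, is
nonzero at some tuple of $d\times d$ matrices over $\F$. We will show that a small
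factor in the dimension pays for squaring the degree. This needs two facts. The
first is that generic matrices can be written so that every polynomial in them is
a scalar to leading order. It uses the classical matrix representation of the Weyl
algebra in characteristic two.

\begin{lemma}\label{lem:scalar}
Let $d=2^r$ with $r\ge1$. There are $d\times d$ matrices $M=(M_a)_{a\in\Sigma}$
over a polynomial ring $\F[\theta,z,t]$, where $\theta$ and $z$ are finite tuples
of variables, with the following properties.
\begin{enumerate}
\item The entries of each $M_a$ are homogeneous of degree one in $z$.
\item Every tuple of $d\times d$ matrices over $\F$ is a specialization of $M$.
\item If $g$ is a noncommutative polynomial with $g(M)\ne0$, then
$g(M)\equiv t^vcI\pmod{t^{v+1}}$ for some $v\ge0$ and some nonzero
$c\in\F[\theta,z]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $n_{2i-1}$ and $n_{2i}$ be the $r$-fold Kronecker products that have the
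$2\times2$ matrix units $E_{12}$ and $E_{21}$, respectively, in factor $i$, and
the identity elsewhere. Put $e_i=\theta_iI+tn_i$ for $1\le i\le2r$. In
characteristic two,
\[
e_i^2=\theta_i^2I,\qquad e_{2i-1}e_{2i}+e_{2i}e_{2i-1}=t^2I,
\]
and all other pairs commute. For $J\subseteq\{1,\dots,2r\}$ let $e_J$ be the
product of the $e_i$ with $i\in J$, in increasing order. Define
$M_a=\sum_Jz_{a,J}e_J$. Property~1 is clear. At $\theta=0$ and $t=1$, the $e_J$ are
the Kronecker products of $I,E_{12},E_{21},E_{11}$. These form a basis of all
$d\times d$ matrices, which gives Property~2.

By the relations above, the span of the $e_J$ over
$C=\F[\theta_1^2,\dots,\theta_{2r}^2,z,t]$ is a ring. So $g(M)=\sum_Jc_Je_J$ with
$c_J\in C$. Let $t^v$ be the largest power of $t$ that divides all $c_J$. Since
$e_i\equiv\theta_iI\pmod t$, the congruence in Property~3 holds with
\[
c=\sum_J(c_J/t^v)\big|_{t=0}\prod_{i\in J}\theta_i .
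\]
In the summand for $J$, the exponent of $\theta_i$ is odd exactly when $i\in J$.
Hence the summands cannot cancel, and $c\ne0$.
\end{proof}

The second fact is that a polynomial function of small width is nonzero at a point
with few distinct coordinates. Its proof ends with the fooling set argument
familiar from set disjointness.

\begin{lemma}\label{lem:few}
Let $\Omega$ be a finite-dimensional vector space over $\F$, and let
$\Phi\colon\Omega^m\to\F$ be a nonzero polynomial function of width at most $w$.
Then $\Phi(\omega_1,\dots,\omega_m)\ne0$ for some tuple with
$|\{\omega_1,\dots,\omega_m\}|\le1+\lceil\log m\rceil\lfloor\log w\rfloor$.
\end{lemma}
\begin{proof}
We use induction on $i=\lceil\log m\rceil$; the case $m=1$ is trivial. Split the
coordinates into two consecutive parts of length at most $2^{i-1}$, and let
$k=1+(i-1)\lfloor\log w\rfloor$. Start from a point where $\Phi\ne0$. Apply the
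induction hypothesis to the left part with the right part fixed, and then to the
right part with the new left part fixed. We obtain a point with $\Phi\neq0$ at
which each part takes at most $k$ values. Replace these values by variables
$x_1,\dots,x_k$ on the left and $y_1,\dots,y_k$ on the right, all ranging over
$\Omega$. This gives a nonzero polynomial $P(x,y)$ whose matrix has rank at most
$w$.

Choose $(x,y)$ with $P(x,y)\ne0$ such that $x_j=y_j$ for as many $j$ as possible.
Say that $x_j\ne y_j$ exactly for $j\le r$. This point has at most $k+r$ distinct
values, so it suffices to prove $2^r\le w$. Fixing the coordinates with $j>r$
leaves a nonzero polynomial $P'$ on $\Omega^r\times\Omega^r$. By maximality, $P'$
vanishes whenever $x_j=y_j$ for some $j\le r$. For points $p_j^0,p_j^1\in\Omega$,
consider the matrix
\[
\Bigl(P'\bigl(p_1^{\sigma_1},\dots,p_r^{\sigma_r};\,
p_1^{1-\tau_1},\dots,p_r^{1-\tau_r}\bigr)\Bigr)_{\sigma,\tau\in\{0,1\}^r}.
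\]
It is diagonal. Each diagonal entry is $P'$ with its variables permuted, and so is
a nonzero polynomial in the $p_j^b$. As $\F$ is infinite, some choice of points
makes all of them nonzero. Hence $2^r\le w$.
\end{proof}

Since the leading terms in Lemma~\ref{lem:scalar} are scalars, the same $d$
dimensions can serve twice: once inside blocks of $\ell$ letters, and once for the
sequence of blocks.

\begin{proposition}\label{prop:square}
Let $d\ge2$ be a power of two, let $\ell\ge2$ and $\rho=(\ell^2+1)w$, and let
$K\ge1+\lceil\log\ell\rceil\log\rho$ be an integer. If $d$ detects $(\ell,K\rho)$,
then $Kd$ detects $(\ell^2,w)$.
\end{proposition}
\begin{proof}
Let $f\ne0$ be homogeneous of degree $D\le\ell^2$ and width at most $w$. Its rank
is at most $(D+1)w\le\rho$. If $D\le\ell$, we take $K$ copies of a witness of
dimension $d$. Otherwise write $D=m(\ell+1)+\ell_m$ with $0\le\ell_m\le\ell$, so
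that $1\le m<\ell$. Put $\ell_i=\ell$ for $i<m$.

\smallskip\noindent\emph{Step 1: a basis.}
Take $M$ from Lemma~\ref{lem:scalar}. Let $U$ be the $\F$-span of the matrices
$u(M)$, for words $u$ of length at most $D$, and let $U_v$ be the subspace of
matrices divisible by $t^v$. On $U_v$, the coefficient of $t^v$ is a scalar
matrix, and taking it is a linear map with kernel $U_{v+1}$. Choose a basis $(b_j)$
of $U$ adapted to the chain $U_0\supseteq U_1\supseteq\cdots$. Then
$b_j\equiv t^{v_j}c_jI\pmod{t^{v_j+1}}$, and the $c_j$ with a common $v_j$ are
linearly independent. Write $u(M)=\sum_j\pi_j(u)b_j$ with $\pi_j(u)\in\F$, and
define
\[
T(j_0,a_1,j_1,\dots,a_m,j_m)=\sum_{u_0,\dots,u_m}
f(u_0a_1u_1\cdots a_mu_m)\prod_{i=0}^m\pi_{j_i}(u_i).
\]
Every cut matrix of $T$ is obtained from the Hankel matrix of $f$ by taking linear
combinations of rows and of columns. So $T$ has width at most $\rho$.

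\smallskip\noindent\emph{Step 2: $T$ is nonzero.}
We construct linear forms $\varphi_i$ on $U$, letters $a_i$, and nonzero
homogeneous polynomials $f_i$ of width at most $w$, starting with $f_0=f$. Given
$f_i$, take a word in its support and let $x$ be what follows its first $\ell_i$
letters. The polynomial $g_i=\sum_{|u|=\ell_i}f_i(ux)\,u$ is nonzero and has width
at most $w$. By the hypothesis and Property~2, $g_i(M)\ne0$. Let $\varphi_i$
extract the coefficient of one monomial in one entry, chosen so that
$\varphi_i(g_i(M))\ne0$. By Property~1, $\varphi_i(u(M))=0$ unless $|u|=\ell_i$. If
$i<m$, write $x=a_{i+1}x'$ and put
\[
f_{i+1}(y)=\sum_u\varphi_i(u(M))\,f_i(ua_{i+1}y).
\]
This has width at most $w$, and $f_{i+1}(x')=\varphi_i(g_i(M))\ne0$. In the end,
\[
\sum_{j_0,\dots,j_m}T(j_0,a_1,\dots,a_m,j_m)\prod_i\varphi_i(b_{j_i})
=\varphi_m(g_m(M))\ne0 .
\]

\smallskip\noindent\emph{Step 3: the leading part.}
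Let $v$ be the minimum of $\sum_iv_{j_i}$ on the support of $T$, and let $T_0$ keep
only the entries that attain it. Multiplying each entry of $T$ by
$t^{\sum_iv_{j_i}-v}$ rescales the rows and columns of every cut matrix over
$\F(t)$, and then setting $t=0$ gives $T_0$. So $T_0$ has width at most $\rho$.

Let $\Omega$ be the space of values $\omega=(\theta,z,s)$, with one additional
coordinate $s$. For a matrix $b$ over $\F[\theta,z,t]$, write
$b^\omega=b(\theta,z,st)$, which is a matrix over $\F[t]$. Then
\begin{equation}\label{eq:lead}
b_j^\omega\equiv t^{v_j}\tilde c_j(\omega)I\pmod{t^{v_j+1}},\qquad
\text{where }\tilde c_j(\omega)=s^{v_j}c_j(\theta,z).
\end{equation}
The polynomials $\tilde c_j$ are linearly independent. Therefore
\[
\Phi(\omega_0,a_1,\omega_1,\dots,a_m,\omega_m)=
\sum_{j_0,\dots,j_m}T_0(j_0,a_1,\dots,a_m,j_m)\prod_i\tilde c_{j_i}(\omega_i)
\]
is nonzero, and it has width at most $\rho$. Fix letters for which it is nonzero
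and apply Lemma~\ref{lem:few}, using $m+1\le\ell$. We obtain a set
$\Omega_0\subseteq\Omega$ of $K$ points and a tuple over $\Omega_0$ at which
$\Phi\ne0$. Keep $\omega_0$ and $\omega_m$ as in this tuple, and define
\[
g=\sum_{\substack{\omega_1,\dots,\omega_{m-1}\in\Omega_0\\a_1,\dots,a_m\in\Sigma}}
\Phi(\omega_0,a_1,\dots,a_m,\omega_m)\;
y_{\omega_0,a_1,\omega_1}\cdots y_{\omega_{m-1},a_m,\omega_m}
\]
in new noncommuting variables $y_{\omega,a,\omega'}$. This polynomial is nonzero
and homogeneous of degree $m<\ell$. Apart from zero rows and columns, its $i$-th
cut matrix is block diagonal with one block for each value of $\omega_i$, and each
block is a submatrix of a cut matrix of $\Phi$. So $g$ has width at most $K\rho$.
By the hypothesis, $g(Y)\ne0$ for some $d\times d$ matrices $Y_{\omega,a,\omega'}$
over $\F$.

\smallskip\noindent\emph{Step 4: the witness.}
With a new variable $\xi$, define $Kd\times Kd$ matrices
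\[
X_a=\operatorname{diag}(M_a^\omega)_{\omega\in\Omega_0}
+\xi\,(Y_{\omega,a,\omega'})_{\omega,\omega'\in\Omega_0}.
\]
In block $(\omega_0,\omega_m)$ of $f(X)$, the coefficient of $\xi^m$ is
\[
\sum T(j_0,a_1,\dots,a_m,j_m)\;
b_{j_0}^{\omega_0}\,Y_{\omega_0,a_1,\omega_1}\,b_{j_1}^{\omega_1}\cdots
Y_{\omega_{m-1},a_m,\omega_m}\,b_{j_m}^{\omega_m},
\]
summed over all $j_i$, all $a_i$, and $\omega_1,\dots,\omega_{m-1}\in\Omega_0$. By
\eqref{eq:lead} and the choice of $v$, the coefficient of $t^v$ in this sum is
$g(Y)$. So $f(X)\ne0$, and it stays nonzero for suitable values $t,\xi\in\F$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dimension}]
Put $\ell_i=2^{2^i}$ and $K=2^{2\kappa+3}$. Let $w_\kappa=R$, and
$w_i=K(\ell_i^2+1)w_{i+1}$ for $0\le i<\kappa$. Then
\[
\log w_0\le2^\kappa+\kappa(2\kappa+4)+2^{\kappa+1}\le7\cdot2^\kappa,
\]
so $K\ge1+\log\ell_i\cdot\log w_0$ for all $i<\kappa$.

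We claim that $2K^i$ detects $(\ell_i,w_i)$ for $0\le i\le\kappa$. For $i=0$,
polynomials of degree at most one are detected by scalar matrices. For degree two,
substitute $p_aE_{12}+q_aE_{21}$ for each letter $a$. The top left entry of the
value is the nonzero bilinear form $\sum_{a,b}f(ab)p_aq_b$. The induction step is
Proposition~\ref{prop:square}.

Now $S$ has a nonzero homogeneous component of degree less than $R\le\ell_\kappa$.
Its cut matrices are submatrices of the Hankel matrix of $S$, so its width is at
most $R=w_\kappa$. Since $2K^\kappa=d(R)$, the lemma follows.
\end{proof}

\section{Folding deterministic pushdown automata}\label{sec:fold}

We now reduce regularity to the vanishing of a family of series. Fix a normal DPDA
$\A$. Suppose that each stack symbol $Z$ is assigned a $Q\times Q$ matrix $N(Z)$ of
series over $\Sigma$. Extend $N$ multiplicatively to $\Gamma^*$, and put
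$W(p\beta)=\sum_qN(\beta)[p,q]$. We regard $W(c)$ as a candidate for $L(c)$. The
\emph{defect} of a configuration $h\beta$ with a reading head $h$ is
\[
\Delta(h\beta)=W(h\beta)-\sum_{h\step{a}qYY'}a\,W(qYY'\beta),
\]
where the sum ranges over the rules of $h$.

\begin{lemma}\label{lem:fold}
From $\A$ one can compute in polynomial time a cascade and matrices $N(Z)$, each of
whose entries is $0$, $1$, or a member of the cascade, such that $L(h_0)$ is regular
if and only if $\Delta(c)=0$ for every reachable configuration $c$ with a reading
head.
\end{lemma}

We use two graphs, both computable in polynomial time. The vertices of the
\emph{head graph} are the heads that occur. Each rule $h\step{a}qYY'$ of such a
head contributes an edge from $qY$ to $h$ labelled $Y'$, and an edge from $rY'$ to
$h$ labelled $\eps$ for every $r$ with $qY\to^*r$. For a head $h$ that occurs,
\begin{equation}\label{eq:heads}
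h\to^*h'\alpha\quad\text{iff some path from $h'$ to $h$ has label $\alpha$.}
\end{equation}
From right to left this is immediate. From left to right it follows by induction
on the length of the computation, according to whether the symbol $Y'$ written in
the first step is ever exposed.

The vertices of the \emph{return graph} are the pairs $(h,q)$ such that $h$ occurs
and $h\to^*q$. There is an edge from a vertex $(h',r)$ to $(h,r')$ labelled $\eta$
whenever the head graph has an edge from $h'$ to $h$ labelled $\eta$, and
$r\eta\to^*r'$. Thus, if a path from $h'$ to $h$ has label $\alpha$ and $(h',r)$ is
a vertex, then every computation $r\alpha\to^*r'$ \emph{lifts} it to a path from
$(h',r)$ to $(h,r')$.

Such an edge is \emph{reading} if $r\eta$ is a reading head. In that case
$(r\eta,r')$ is a vertex, which we call the \emph{letter} of the edge. It has an
edge labelled $\eps$ to the same endpoint $(h,r')$. The \emph{trace} of a path is
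the sequence of letters of its reading edges. It is a word over the set $\T$ of
vertices with a reading head.

We write $A\preceq B$ if there is a path from $A$ to $B$, and $A\prec B$ if in
addition there is none from $B$ to $A$. Paths and cycles may repeat vertices. A
vertex is \emph{pumping} if it lies on a cycle with a reading edge.

\begin{lemma}\label{lem:order}
Let a path from $A$ to a non-pumping vertex $B$ have trace $C_1\cdots C_k$. Then
every member $C$ of the list $A,C_1,\dots,C_k$ satisfies $C\preceq B$, and every
member except possibly the last satisfies $C\prec B$.
\end{lemma}
\begin{proof}
Each $C_i$ has an edge to the endpoint of the $i$-th reading edge. So every member
$C$ has a path to $B$, and this path contains a reading edge unless $C$ is last. In
the former case, $B\preceq C$ would make $B$ pumping.
\end{proof}

The pumping vertices are the self-embedding nonterminals of the usual grammar for
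$\A$, and grammars without self-embedding generate regular languages~\cite{Chomsky}.
We will therefore eliminate the pumping vertices. For this, each of them needs a
cycle that can be left silently only towards a strictly larger vertex.

Write $r\cdot\alpha=r'$ if $r\alpha\step{\eps}r'$. This is a partial action of
$\Gamma^*$ on $Q$. If a path from $(h,r)$ with label $\alpha$ has a reading edge,
then $r\cdot\alpha$ is undefined, because the path follows the silent pops up to
its first reading edge. The next proof shrinks an image greedily, as one does for
synchronizing words~\cite{Eppstein}.

\begin{proposition}\label{prop:loop}
For every pumping vertex $A=(h,q)$ one can compute in polynomial time the label
$\alpha_A$ of a cycle at $A$ with a reading edge, such that the set
$I_A=Q\cdot\alpha_A$ has the following properties.
\begin{enumerate}
\item The word $\alpha_A$ permutes $I_A$.
\item If $r\in I_A$ and $A\preceq(h,r)$, then $A\prec(h,r)$.
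\end{enumerate}
\end{proposition}
\begin{proof}
Start with the label $\alpha$ of a shortest cycle at $A$ with a reading edge, and
let $I=Q\cdot\alpha$. While some cycle at $A$ has a label $\gamma$ with
$|I\cdot\gamma|<|I|$, replace $\alpha$ by $\alpha\gamma$ and $I$ by $I\cdot\gamma$.
Such a $\gamma$ is undefined on a state of $I$ or merges two of them. So it can be
found, with polynomial length, by a search in the product of the return graph with
$(Q\cup\{\text{undefined}\})^2$. There are at most $|Q|$ rounds. At the end, the
label of every cycle at $A$ is total and injective on $I$. Since
$I\cdot\alpha\subseteq I$, Property~1 follows.

Suppose that $r\in I$ and $A\preceq(h,r)\preceq A$. Let $\gamma_1$ label a path from
$A$ to $(h,r)$. Let $\gamma_2$ label a path from $(h,r)$ to $A$ with a reading edge,
which exists because $A$ is pumping. Choose $c\ge1$ such that $\alpha^c$ fixes $I$
pointwise. By lifting, $\alpha^c$ labels a cycle at $(h,r)$. Hence
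$\gamma_1\alpha^c\gamma_2$ labels a cycle at $A$, and is total and injective on $I$.
Then $\gamma_1\alpha^c$ maps $I$ injectively into $I$, so it maps some state to $r$.
But $r\cdot\gamma_2$ is undefined, a contradiction.
\end{proof}

Define $Q\times Q$ matrices $P(Z)$ of polynomials over the alphabet $\T$ by
\[
P(Z)[p,q]=\begin{cases}
\text{the letter }(pZ,q)&\text{if }(pZ,q)\in\T,\\
1&\text{if }pZ\step{\eps}q,\\
0&\text{otherwise,}
\end{cases}
\]
and extend $P$ multiplicatively. Put $e=|Q|!$. The next lemma describes the effect
of popping a large number of copies of $\alpha_A$.

\begin{lemma}\label{lem:limit}
Let $A=(h,q)$ be pumping and let $r\in Q$. One can compute in polynomial time an
automaton for a proper series $\Lambda_h[q,r]$ over $\T$ such that
\[
P(\alpha_A^j)[q,r]\equiv_j\Lambda_h[q,r]\quad\text{for all multiples $j$ of $e$.}
\]
If $\Lambda_h[q,r]\neq0$, then $A\prec(h,r)$, and every word in its support is the
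trace of a path from $A$ to $(h,r)$.
\end{lemma}
\begin{proof}
Write $\alpha=\alpha_A$. We \emph{run} a word $x\in\T^*$ from state $q$ on the
infinite stack $\alpha\alpha\cdots$ as follows. A silent head is popped by its rule.
At a reading head $pZ$, the next letter of $x$ must exist and have the form
$(pZ,p')$. It is consumed, $Z$ is popped, and the state becomes $p'$. The coefficient
of $x$ in $P(\alpha^j)[q,r]$ is $1$ if, after $j$ copies of $\alpha$, the run has
consumed all of $x$ and is in state $r$. Otherwise it is $0$.

Let $|x|<j$, where $e$ divides $j$. A run that pops $j$ copies pops one of them
silently. From then on it is silent forever, and between copies its state lies in
$I_A$. In particular, its state after $j$ copies recurs after every later multiple
of $e$ copies. So we may take $\Lambda_h[q,r]=0$ for $r\notin I_A$.

For $r\in I_A$, let $c\le|Q|$ be the length of the orbit of $r$ under $\alpha$. The
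coefficient of $x$ is $1$ exactly when the run is infinite, consumes all of $x$, and
is in state $r$ after some multiple of $c$ copies. This condition does not depend on
$j$, and we let $\Lambda_h[q,r]$ be the set of words that satisfy it. It is checked
by a deterministic automaton that stores the state and the stack position modulo
$c|\alpha|$, with the silent stretches precomputed. The empty word fails it, because
$q\cdot\alpha$ is undefined.

A word of $\Lambda_h[q,r]$ comes from a computation $q\alpha^j\to^*r$. By lifting, it
is the trace of a path from $A$ to $(h,r)$. As $r\in I_A$,
Proposition~\ref{prop:loop} gives $A\prec(h,r)$.
\end{proof}

For every head $h$ that occurs, define a matrix $E_h$ of series over $\T$ row by row:
\[
E_h[q,\cdot]=\begin{cases}
\text{the unit vector at }q&\text{if $(h,q)$ is a non-pumping vertex,}\\
\sum_r\Lambda_h[q,r]\,E_h[r,\cdot]&\text{if $(h,q)$ is a pumping vertex,}\\
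0&\text{if $(h,q)$ is not a vertex.}
\end{cases}
\]
The recursion is well founded by Lemma~\ref{lem:limit}. Every word in the support of
$E_h[q,r]$ is the trace of a path from $(h,q)$ to $(h,r)$, and $(h,r)$ is then
non-pumping. If we complete $\Lambda_h$ with zero rows, then $E_h$ is $\Lambda_h^*$
times a diagonal $0/1$ matrix. So automata for its entries can be computed in
polynomial time.

For $B=(h,r)\in\T$, consider the following series over $\Sigma\cup\T$:
\[
F_B=\sum_{h\step{a}qYY'}a\,\bigl(P(YY')E_h\bigr)[q,r].
\]
Every word in its support starts with a letter of $\Sigma$. Hence the system
$N_B=F_B(N)$, where $F_B(N)$ denotes the result of substituting $N_C$ for each
$C\in\T$, has a unique solution in proper series $N_B$ over $\Sigma$. Let $N(Z)$
result from $P(Z)$ by the same substitution. For every reading head $h=pZ$ that
occurs, we then have
\begin{equation}\label{eq:N}
N(Z)[p,\cdot]=\sum_{h\step{a}qYY'}a\,N(YY')[q,\cdot]\,E_h(N).
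\end{equation}
Note also that $N(\gamma)[p,q]\ne0$ implies $p\gamma\to^*q$. Without the factor
$E_h(N)$, equation \eqref{eq:N} would define the languages
$\{w\mid pZ\step{w}q\}$. With it, a return through a pumping vertex $A$ continues as
if arbitrarily many copies of $\alpha_A$ lay below.

\begin{example}
Consider the second automaton from the introduction. For brevity we start it in $pZD$
and omit the silently popped symbols that pad right-hand sides to length two. Its
rules are
\begin{align*}
pZ&\step{a}pZB,& qB&\step{b}q,& qD&\step{b}qD,& rB&\step{\eps}r,\\
pZ&\step{c}q,& qB&\step{d}r,& qD&\step{d}r,& rD&\step{\eps}r.
\end{align*}
The vertex $A=(pZ,q)$ is pumping, with $\alpha_A=B$ and $I_A=\{r\}$. We get
$E_{pZ}(N)[q,r]=b^*d$. So $N(Z)[p,q]=0$ and $N(Z)[p,r]=a^*cb^*d$, and all defects
vanish. If we delete the rule $qD\step{b}qD$, the language is no longer regular. The
matrix $N(Z)$ does not change, but now $\Delta(pZD)=cbb^*d\ne0$.
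\end{example}

\begin{proposition}\label{prop:correct}
If $L(h_0)$ is regular, then $W(c)=L(c)$ for every reachable configuration $c$.
\end{proposition}
\begin{proof}
Let $V(\beta)$ be the column vector $(L(q\beta))_{q\in Q}$. We prove by induction on
$k$ that
\begin{equation}\label{eq:claim}
N(\gamma)[p,\cdot]\,V(\beta)\equiv_kL(p\gamma\beta)
\quad\text{whenever $p\gamma\beta$ is reachable.}
\end{equation}
This suffices, since all entries of $V(\eps)$ are $1$. The case $k=0$ is trivial.
Assume \eqref{eq:claim} for $k$. We first show that
\begin{equation}\label{eq:E}
E_h(N)[q,\cdot]\,V(\beta)\equiv_kL(q\beta)
\quad\text{whenever $h\beta$ is reachable and $(h,q)$ is a vertex.}
\end{equation}
We use downward induction along $\prec$. For non-pumping vertices there is nothing to
prove. Let $A=(h,q)$ be pumping and write $\alpha=\alpha_A$. Then $h\to^*h\alpha$,
and $q\alpha\step{v}q$ for some word $v$. All configurations $q\alpha^i\beta$ are
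reachable, so they have finitely many languages. Hence
$L(q\alpha^i\beta)=L(q\alpha^{i+j}\beta)$ for some $i$ and some multiple $j\ge k$ of
$e$. Taking the left quotient by $v^i$ gives $L(q\beta)=L(q\alpha^j\beta)$. Now
\begin{align*}
E_h(N)[q,\cdot]\,V(\beta)
&\equiv_k\sum_r\Lambda_h[q,r](N)\,L(r\beta)
&&\text{by \eqref{eq:E} for larger vertices,}\\
&\equiv_kN(\alpha^j)[q,\cdot]\,V(\beta)&&\text{by Lemma~\ref{lem:limit},}\\
&\equiv_kL(q\alpha^j\beta)=L(q\beta)&&\text{by \eqref{eq:claim}.}
\end{align*}
This proves \eqref{eq:E}.

Next we prove \eqref{eq:claim} for $k+1$, by induction on $|\gamma|$. It is trivial
for $\gamma=\eps$, and for $\gamma=Z$ with $pZ$ silent. If $h=pZ$ is reading, then
\eqref{eq:N}, \eqref{eq:E}, and \eqref{eq:claim} for $k$ give
\[
N(Z)[p,\cdot]V(\beta)\equiv_{k+1}\sum_{h\step{a}qYY'}a\,N(YY')[q,\cdot]V(\beta)
\equiv_{k+1}\sum_{h\step{a}qYY'}a\,L(qYY'\beta)=L(h\beta).
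\]
Here \eqref{eq:E} applies because $N(YY')[q,r]\ne0$ makes $(h,r)$ a vertex. Finally,
let $\gamma=Z\gamma'$. If $N(Z)[p,q]\ne0$, then $q\gamma'\beta$ is reachable. So the
cases of $\gamma'$ and of $Z$ yield
\[
N(\gamma)[p,\cdot]V(\beta)\equiv_{k+1}N(Z)[p,\cdot]V(\gamma'\beta)
\equiv_{k+1}L(p\gamma\beta).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fold}]
We first arrange the series $N_B$ into a cascade. Let $B=(h,r)\in\T$ and take a word
$aC_1\cdots C_k$ in the support of $F_B$. Then $B$ is non-pumping, and
$C_1\cdots C_k$ occurs in a product $P(Y)[q,p]\,P(Y')[p,p']\,E_h[p',r]$ for a rule
$h\step{a}qYY'$. So it is the trace of a path from $(qY,p)$ through $(h,p')$ to $B$,
preceded by the letter $(qY,p)$ if $qY$ is reading. By Lemma~\ref{lem:order},
$C_i\preceq B$ for all $i$, and $C_i\prec B$ for $i<k$.

Let $\mathcal S$ be the intersection of $\T$ with a strongly connected component of
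the return graph. For $B\in\mathcal S$ we can thus write
\[
F_B=G_B+\sum_{C\in\mathcal S}H_{B,C}\,C,
\]
where $G_B$ and $H_{B,C}$ are proper series over $\Sigma\cup\{C'\in\T\mid C'\prec B\}$.
An automaton for $G_B$ arises from one for $F_B$ by dropping all other letters. For
$H_{B,C}$ we also replace the final vector $\nu$ by $\mu(C)\nu$. The vector
$(N_B)_{B\in\mathcal S}$ equals $(H^*G)(N)$. Listing the components in topological
order gives a cascade, in polynomial time.

If $L(h_0)$ is regular, then the defects of reachable configurations vanish by
Proposition~\ref{prop:correct}. Conversely, suppose that they vanish. On reachable
configurations, both $X=W$ and $X=L$ then satisfy
\[
X(q)=1,\qquad X(h\beta)=X(q\beta)\ \text{ if }h\step{\eps}q,\qquad
X(h\beta)=\sum_{h\step{a}qYY'}a\,X(qYY'\beta)\ \text{ if $h$ is reading.}
\]
These equations determine every coefficient, by induction on the length of the word
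and then on the height of the stack. So $L(h_0)=W(h_0)$. This series has finite rank,
as the members of a cascade do (see Lemma~\ref{lem:rank} below). Hence $L(h_0)$ is
regular.
\end{proof}

\section{Deciding regularity of deterministic pushdown automata}\label{sec:decide}

It remains to test the infinitely many defects. From now on, a \emph{defect} always
means the defect of a reachable configuration with a reading head.

\begin{lemma}\label{lem:test}
Given a normal DPDA and the output of Lemma~\ref{lem:fold}, of total size $n$, one can
test in randomized time $n^{O(\log n)}$ whether all defects vanish. The test always
accepts if they do, and it rejects with probability at least $1/2$ otherwise.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A language $L$ is regular if and only if $L\$$ is. Apply Lemmas~\ref{lem:normal},
\ref{lem:fold} and~\ref{lem:test} in turn.
\end{proof}

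\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
We use a reduction in the style of Friedman and Greibach~\cite{FG}. From DPDA for $L_1$
and $L_2$, and new letters $a,b,\#$, build a DPDA for
\[
L=\{a^ib^i\#u\mid i\geq 0,\ u\in L_1\}\cup\{a^ib^j\#u\mid i\ne j,\ u\in L_2\}.
\]
If $L_1=L_2$, then $L=a^*b^*\#L_1$ is regular. If $u$ lies in exactly one of $L_1$ and
$L_2$, then $\{x\mid x\#u\in L\}$ is $\{a^ib^i\mid i\ge0\}$ or its complement in
$a^*b^*$, so $L$ is not regular.
\end{proof}

Towards Lemma~\ref{lem:test}, let $\one$ be the all-ones column vector. For a reading
head $h=pZ$ we have
\[
\Delta(h\beta)=\delta_h\,N(\beta)\,\one,\qquad\text{where }
\delta_h=N(Z)[p,\cdot]-\sum_{h\step{a}qYY'}a\,N(YY')[q,\cdot].
\]
We append the entries of the rows $\delta_h$ to the cascade. This increases its size
polynomially, and we keep writing $n$ for the total size.

\begin{lemma}\label{lem:rank}
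All members of the cascade lie in a stable space $U$ that contains $1$ and has dimension
at most $(n+1)^{n+1}$. The rank of $\Delta(h\beta)$ is at most $(|\beta|+1)(n+1)^{n+2}$.
\end{lemma}
\begin{proof}
Start with the span of $1$ and $\Sigma$. Suppose that a stable space $U$ contains $1$,
$\Sigma$ and $S_1,\dots,S_{i-1}$. Let $f_1,\dots,f_s$ be the series recognized from the
states of the $i$-th automaton, after substitution. Then $f_p=\nu_p+\sum_qg_{p,q}f_q$
with proper series $g_{p,q}\in U$. By \eqref{eq:leibniz}, $a^{-1}f_p\in\sum_qUf_q$, and
hence $U+\sum_qUf_q$ is stable. This space contains $S_i$ and has dimension at most
$(s+1)\dim U$. The first claim follows.

For the second claim, let $\beta=Z_1\cdots Z_m$. For $0\le i\le m$, let $g_{i,q}$ be the
$q$-th entry of $N(Z_{i+1}\cdots Z_m)\one$, and put $U_i=\sum_{j\ge i}\sum_qUg_{j,q}$.
Then $U_m=U$, and $g_{i,q}\in U_{i+1}$ for $i<m$. By \eqref{eq:leibniz} and downward
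induction, every $U_i$ is stable. The defect lies in $U_0$, which has dimension at most
$(m+1)|Q|\dim U$.
\end{proof}

Suppose that each member of the cascade is assigned a $d\times d$ matrix over some field.
Then $N(Z)$, $\delta_h$ and $\one$ become block matrices $\hat N(Z)$, $\hat\delta_h$ and
$\hat\one$, where the series $1$ becomes the identity. We extend $\hat N$
multiplicatively.

\begin{lemma}\label{lem:saturate}
With a number of field operations polynomial in $n$ and $d$, one can decide whether
$\hat\delta_h\hat N(\beta)\hat\one\ne0$ for some reachable $h\beta$ with $h$ reading. If
so, then this holds for one with $|\beta|\le n^3d$.
\end{lemma}
\begin{proof}
By \eqref{eq:heads}, $h\beta$ is reachable if and only if $\beta$ labels a path from $h$
to $h_0$. Let $\mathcal W_h^i$ be the span of the columns of $\hat N(\beta)\hat\one$ over
such paths with at most $i$ edges. Then $\mathcal W_h^{i+1}$ is the sum of
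$\mathcal W_h^i$ and the spaces $\hat N(\eta)\mathcal W_{h'}^i$, over all edges from $h$
to $h'$ with label $\eta$. The sum of the dimensions over all heads is at most
$|Q|^2|\Gamma|d\le n^3d$, so the iteration stabilizes within that many rounds. It remains
to check whether $\hat\delta_h$ annihilates the final space for every reading head $h$.
\end{proof}

\begin{proposition}\label{prop:witness}
There is a number $R=2^{O(n\log n)}$, computable in polynomial time, with the following
property. If some defect is nonzero, then there is a nonzero defect $\Delta(h\beta)$ of
rank at most $R$ with $|\beta|<R$.
\end{proposition}
\begin{proof}
Take a nonzero defect $\Delta(h\beta)$ with $|\beta|$ minimal, and let
$R_0=(|\beta|+1)(n+1)^{n+2}$. By Lemmas~\ref{lem:rank} and~\ref{lem:dimension}, one of
its homogeneous components is nonzero at a tuple $X$ of dimension $d(R_0)$. So the defect
survives the ring homomorphism $S\mapsto S(tX)$ into matrices over the field of Laurent
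series $\F((t))$. By Lemma~\ref{lem:saturate} and minimality, $|\beta|\le n^3d(R_0)$.

There is an absolute constant $c$ with $d(x)\le c\sqrt x$ for all $x\ge4$. Therefore
$R_0\le2cn^3(n+1)^{n+2}\sqrt{R_0}$, and we can take $R=\bigl(2cn^3(n+1)^{n+2}\bigr)^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:test}]
Take $R$ from Proposition~\ref{prop:witness}, and put $d=d(R)=n^{O(\log n)}$ and
$b=(nd+1)^n$. Let $\K$ be a field with $2^k\ge2(R+1)b$ elements, where $k=2\cdot3^j$ is
polynomial in $n$. It is given by the irreducible polynomial $x^k+x^{k/2}+1$
over $\F_2$~\cite{vanLint}.

The test chooses matrices $X_a\in\K^{d\times d}$, for $a\in\Sigma$, uniformly at random.
It then evaluates the members of the cascade in order. If the $i$-th automaton is
$(\lambda,\mu,\nu)$, it sets
\begin{equation}\label{eq:eval}
X_{y_i}=(\lambda\otimes I)\,B_i^{-1}\,(\nu\otimes I),\qquad\text{where }
B_i=I-\sum_{y\in\Sigma\cup\{y_1,\dots,y_{i-1}\}}\mu(y)\otimes X_y .
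\end{equation}
If some $B_i$ is singular, the test accepts. Otherwise it applies
Lemma~\ref{lem:saturate} and rejects if it finds a nonzero value. The running time is
polynomial in $n$ and $d$.

For the analysis, let the entries of the $X_a$ be independent commuting variables $x$.
Substitution is a ring homomorphism from series with coefficients in $\F_2$ to matrices
over $\F_2[[x]]$. Each $B_i$ is the identity at $x=0$, and \eqref{eq:eval} computes the
image of $S_i$, which is thus a matrix of rational functions. Put $D_0=1$ and
$D_i=D_{i-1}\det(D_{i-1}B_i)$. By induction and Cramer's rule, $D_i(0)=1$, and both $D_i$
and the entries of $D_iX_y$, for $y\in\Sigma\cup\{y_1,\dots,y_i\}$, are polynomials of
degree at most $(nd+1)^i$. Let $D$ be the last of the $D_i$. At a point over $\K$, all
inversions succeed exactly when $D\ne0$ there, and the test then computes the values of
these rational functions.

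If all defects vanish, then so do their values, and the test accepts. Otherwise, take
$\Delta(h\beta)$ from Proposition~\ref{prop:witness}. Its homogeneous components have
images of different degrees in $x$, so its image is nonzero by
Lemma~\ref{lem:dimension}. Multiplying a nonzero entry of the image by $D^{|\beta|+2}$
gives a nonzero polynomial that is divisible by $D$ and has degree at most $(R+1)b$. By
the Schwartz--Zippel lemma~\cite{Schwartz,Zippel}, it vanishes at the random point with
probability at most $(R+1)b/|\K|\le1/2$. Whenever it does not vanish, the test rejects.
\end{proof}

\section{Concluding Remarks}\label{sec:conc}

We have lowered the upper bound for regularity of DPDA from doubly exponential time to
randomized quasi-polynomial time. The proof also shows why the example of Meyer and
Fischer is no obstacle. A regular language given by a DPDA may have doubly exponentially
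many residuals, but by Proposition~\ref{prop:correct} and Lemma~\ref{lem:rank} they span a
space of singly exponential dimension over $\F_2$. Moreover, the language has a
description by a cascade that can be computed in polynomial time.

\smallskip\noindent\textbf{Open problems.}
Two steps separate Theorem~\ref{thm:main} from the known $\mathsf{P}$-hardness. The first
is the matrix dimension, which is the only superpolynomial cost in the algorithm. If
Lemma~\ref{lem:dimension} holds with dimension $(\log R)^{O(1)}$, then regularity is in
$\mathsf{coRP}$. The second is the use of randomness. By the reduction behind
Corollary~\ref{cor:equiv}, a deterministic polynomial algorithm would also decide
equivalence of DPDA that accept finite languages, so that problem is a natural one to
study first.

\end{document}
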